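# Dynamic Minimum Spanning Forest in $O(\log^4 n)$ Worst-Case Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain the exact minimum spanning forest of an $n$-vertex graph under edge insertions and deletions in $O(\log^4 n)$ worst-case time per update. The algorithm is Monte Carlo and works against an adaptive adversary. Its running time matches the classical amortized bound of Holm, de Lichtenberg and Thorup. We also give a deterministic algorithm with worst-case update time $2^{O(\sqrt{\log n})}$. Neither algorithm uses expander decomposition or expander pruning.

## 1. Introduction

In the dynamic minimum spanning forest (MSF) problem, a weighted graph on $n$ vertices undergoes edge insertions and deletions. After each update we must report the changes to its MSF.

### Previous results

The worst-case update time stood for a long time at $O(\sqrt n)$ [Fre85, EGIN97]. Nanongkai, Saranurak and Wulff-Nilsen [NSW17] gave a Las Vegas algorithm with worst-case update time $n^{O(\log\log\log n/\log\log n)}$. The best results we know of today are the following.

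* **Randomized, worst case.** Meierhans, Probst Gutenberg and Yeh [MPY26], building on [MP26], achieve $\log^{O(1)}n$ with high probability against an adaptive adversary. Their main theorem leaves the exponent unspecified. The algorithm combines recursive expander decompositions, worst-case expander pruning and a rebuilding hierarchy. For scale, one call to the standard static decomposition routine [SW19] costs $O(\phi^{-1}\log^4 n)$ per edge, and here $\phi^{-1}$ is polylogarithmic.
* **Deterministic, worst case.** Chuzhoy et al. [CGL+20] derandomized [NSW17] and obtained $n^{o(1)}$. The algorithm of [MPY26] also becomes deterministic given a deterministic expander decomposition. The known bounds for that task lose a factor of $2^{\Omega(\sqrt{\log n\log\log n})}$ in time or in quality; see [CGL+20, CS20].
* **Amortized.** Holm, de Lichtenberg and Thorup [HLT01] achieve $O(\log^4 n)$. Holm, Rotenberg and Wulff-Nilsen [HRW15] achieve $O(\log^4 n/\log\log n)$ in expectation.
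* **Connectivity only.** The Monte Carlo technique of Kapron, King and Mountjoy [KKM13] gives $O(\log^4 n)$ worst-case time [GKKT15]. It needs an oblivious adversary and does not give the exact MSF.

### New results

We use a word RAM with $\Theta(\log n)$-bit words, on which a random word can be drawn in constant time. Weights are only compared, and ties are broken by a fixed order on vertex pairs. The graph is simple and starts with no edges. Both algorithms take $O(n\log n)$ time to initialize. Logarithms are to base 2.

**Theorem 1.** For every constant $c\ge1$ there is a randomized dynamic MSF algorithm that spends $O(\log^4 n)$ time on every update. On any sequence of at most $n^c$ updates, all its outputs are correct with probability at least $1-n^{-c}$. This holds even if the adversary sees all random bits drawn so far.

**Theorem 2.** There is a deterministic dynamic MSF algorithm that spends $O(2^{6\sqrt{\log n}})$ time on every update.

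Theorem 1 brings the worst-case bound within a $\log\log n$ factor of the best amortized bound. It also achieves, for exact MSF against an adaptive adversary, the time bound that [GKKT15] achieves for connectivity against an oblivious one. Theorem 2 improves the deterministic bounds above. It strengthens the main theorem of [NSW17] in both running time and guarantee.

Theorem 1 is Monte Carlo: unlike the algorithms of [NSW17] and [MPY26], it does not detect its errors. We do not obtain a Las Vegas $O(\log^4 n)$ bound or a deterministic polylogarithmic bound.

### Approach and credit

We set most non-tree edges aside, because lighter edges connect their ends. Each deletion forces us to reconsider a few of them. Reconsidered edges are handled like new insertions, so their number adds up over the levels of a hierarchy instead of multiplying. This principle is from [MP26, MPY26]. Section 5 implements it with constant overhead per edge and level. It uses background rebuilding as in [NSW17] and pieces of an Euler tour as in [KKPT16].

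The main new ingredient is the way edges are set aside (Section 3). We scan the edges by increasing weight and average probability distributions across each edge.

1. An entropy argument shows that, at most edges, the two distributions were already nearly equal. Such an edge is bypassed by a spread-out family of lighter paths. Similar entropy arguments appear in [KKOV07, BDKY15].
2. We find these edges in linear time. We use a discrete form of Indyk's $\ell_1$ sketch [Ind06], rounded as in randomized load balancing [SS12].
3. We track the damage done by deletions with tokens that move as in a balancing network [AHS94]. This takes the place of expander pruning.

Theorem 2 uses explicit short cycles instead (Section 4).

## 2. Guards

Assume $n\ge16$ and put $\lambda=\lceil\log n\rceil$. Vertices of auxiliary graphs are called *nodes*.

**Definition.** Let $P\ge1$ and $W\ge R\ge\kappa\ge1$ depend only on $n$. A *guard with parameters $(\kappa,P,R,W)$* receives a multigraph $H$, possibly with loops, such that:

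* $H$ has $k$ edges, given in a linear order, where $\kappa\le k\le n^2$;
* $H$ has maximum degree at most $\kappa$ and at most $3k/\kappa$ nodes.

The guard must satisfy three requirements.

* **(G1)** In $O(Pk)$ time it declares at least $3k/4$ edges *held*.
* **(G2)** The operation $\mathrm{fail}(v)$, called at most once per node, marks $v$ as failed. It takes $O(W)$ time and lists at most $R$ held edges, which are *released*. A released edge is no longer held.
* **(G3)** Initially and after each operation, the ends of every held edge $x$ are joined by a walk that uses only edges earlier than $x$ and contains no failed node. The walk may have length zero.

A randomized guard *errs* if it ever violates one of these requirements. The theorems follow from three propositions.

**Proposition 3.** For every constant $c\ge1$ there is a randomized guard with
$$\kappa=O(\log n),\qquad P=O(1),\qquad R=O(\log^2n),\qquad W=O(\log^3n)$$
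that errs with probability at most $n^{-2c}$. This holds even if each failed node is chosen with knowledge of all earlier random bits. The guard uses lookup tables that depend only on $n$ and take $O(n)$ time to build.

**Proposition 4.** Let $D=2^{\lceil\sqrt{2\lambda}\rceil}$. There is a deterministic guard with $\kappa=24D^2$, $P=O(D)$ and $R=W=O(D^3)$.

**Proposition 5.** A guard with parameters $(\kappa,P,R,W)$ yields a dynamic MSF algorithm with initialization time $O(n\log n)$ and worst-case update time
$$O(W\log n+PR\log^2n).$$
The algorithm is deterministic apart from its guards, and it is correct as long as no guard errs. It builds at most $t$ guards during the first $t$ updates.

## 3. The randomized guard

Let $\kappa$ be the power of two in $[C\lambda,2C\lambda)$. Here $C\ge2^{26}$ is a constant, chosen at the end of the section. All loops of $H$ are held initially, and a loop is released when its node fails. It remains to handle the other edges.

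### 3.1 The averaging network

We build a network of *wires* and *gates*. Every wire belongs to a node and has an integer *age*. During the construction each node has one *current* wire. Initially this is a *source* wire of age 0.

Process the non-loop edges in order. The edge $uv$ becomes a gate $g$. The gate consumes the current wires $a,b$ of $u,v$, which are its *inputs*. It creates new current wires $a',b'$ at $u,v$, which are its *outputs*. Both outputs have age
$$\left\lceil\frac{\mathrm{age}(a)+\mathrm{age}(b)}2\right\rceil+1 .$$
If this age equals $\kappa$, we *reset*: the wires $a',b'$ are abandoned, and $u,v$ receive new source wires of age 0.

A wire that is never consumed is *terminal*. Every non-terminal wire has age less than $\kappa$. Whenever a gate is under discussion, $a,b$ denote its inputs and $a',b'$ its outputs. The network is deterministic and takes $O(k)$ time to build.

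Let $\sigma$ be the number of sources. A gate raises the total age of the current wires by at most 3, and a reset lowers it by $2\kappa$. So there are at most $3k/(2\kappa)$ resets, and
$$\sigma\le 6k/\kappa. \tag{1}$$
There are at most $3k$ wires. Exactly $\sigma$ of them are terminal, since every gate consumes two wires and creates two.

The *backward walk* from a wire stops if the wire is a source. Otherwise it passes through the gate that created the wire, moves to a uniformly random input of that gate, and continues from there. For the backward walk from $w$, define:

* $p_w$, the distribution of the source where it stops;
* $q_w(g)$, the probability that it passes through gate $g$;
* $d_w$, the probability that it visits a wire of a failed node, counting $w$ itself.

Only $d_w$ changes over time. We have $p_{a'}=p_{b'}=(p_a+p_b)/2$. By induction on the construction,
$$\sum_g q_w(g)\le \mathrm{age}(w). \tag{2}$$
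The *discrepancy* of a gate $g$ is $\Delta_g=\|p_a-p_b\|_1$.

**Lemma 6.** At most $k/4$ gates have $\Delta_g>2^{-9}$.

*Proof.* Let $\mathrm{Ent}$ denote entropy in nats. For a gate $g$, put $\bar p=(p_a+p_b)/2$. Pinsker's inequality $\mathrm{KL}(p\|q)\ge\frac12\|p-q\|_1^2$ gives
$$\mathrm{Ent}(p_{a'})+\mathrm{Ent}(p_{b'})-\mathrm{Ent}(p_a)-\mathrm{Ent}(p_b)=\mathrm{KL}(p_a\|\bar p)+\mathrm{KL}(p_b\|\bar p)\ge\Delta_g^2/4 .$$
Sum over all gates. Sources have entropy zero, so the left side telescopes to the total entropy of the terminal wires. This is at most $\sigma\ln\sigma\le2\lambda\sigma$.

By (1), $\sum_g\Delta_g^2\le48k\lambda/\kappa$. So the number of gates with $\Delta_g>2^{-9}$ is at most $48\cdot2^{18}k\lambda/\kappa\le k/4$. ∎

**Lemma 7.** If $\Delta_g\le1$ and $d_a+d_b<1/2$, then the edge of $g$ has a walk as required in (G3).

*Proof.* Let $p'_w(j)$ be the probability that the backward walk from $w$ avoids failed nodes and stops at source $j$. Then $p'_w\le p_w$ and $\|p_w-p'_w\|_1=d_w$. Hence
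$$\sum_j\min\{p'_a(j),p'_b(j)\}\ \ge\ 1-\Delta_g/2-d_a-d_b\ >\ 0 .$$
So some source is reached from both $a$ and $b$ by backward walks that avoid failed nodes. Each step of these walks either stays at its node or crosses the edge of a gate earlier than $g$. Together the two walks join the ends of $g$. ∎

### 3.2 Testing all gates in linear time

**Lemma 8.** There is a randomized test that, with probability at least $1-ke^{-\kappa/128}-2^{-\kappa}$, does all of the following:

* it runs in $O(k)$ time;
* it accepts every gate with $\Delta_g\le2^{-9}$;
* it rejects every gate with $\Delta_g>1$.

*Proof.* The test consists of $\kappa$ independent trials.

**One trial.** Each source $j$ independently draws $\zeta_j=\pm2^{I_j}$ with a uniform sign. The exponent lies in $\{0,\dots,\lceil\log\sigma\rceil\}$ and satisfies $\Pr[I_j\ge i]=2^{-i}$ in that range. Thus
$$\Pr[|\zeta_j|\ge y]\le\frac1y\quad(y>0),\qquad\Pr[|\zeta_j|\ge y]\ge\frac1{2y}\quad(1\le y\le\sigma). \tag{3}$$

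Every wire $w$ gets an integer *load* $z_w$. Source $j$ gets $128\zeta_j$. A gate gives its outputs the floor and the ceiling of $(z_a+z_b)/2$, in uniformly random order. The trial *flags* the gate if $|z_a-z_b|\ge16$.

The test accepts a gate if fewer than $3\kappa/16$ trials flag it.

**Step 1: the sketch without rounding.** We claim that for every $x\in\mathbb R^\sigma$ and $y>0$,
$$\Pr[|\langle x,\zeta\rangle|\ge y]\le3\|x\|_1/y, \tag{4}$$
$$\Pr[|\langle x,\zeta\rangle|\ge1/4]\ge0.3\qquad\text{if }\|x\|_1\ge1. \tag{5}$$

For (4), the probability that some $|x_j\zeta_j|$ is at least $y$ is at most $\|x\|_1/y$, by (3). Replace all such terms by zero. The resulting terms are independent and symmetric. The $j$th has second moment at most $\int_0^y2u\,(|x_j|/u)\,du=2y|x_j|$. By Chebyshev's inequality, their sum has absolute value at least $y$ with probability at most $2\|x\|_1/y$. This proves (4).

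For (5), we first show that some term has $|x_j\zeta_j|\ge1/4$ with probability at least $1-1/e$. This is certain if some $|x_j|\ge1/4$. Otherwise, consider the coordinates with $|x_j|\ge1/(2\sigma)$. Their absolute values sum to at least $1/2$. By (3), each gives such a term with probability at least $2|x_j|$, independently of the others. The bound $1-1/e$ follows.

Now condition on all magnitudes and suppose such a term exists. Fix the signs of all other terms. At least one of the two signs of this term makes $|\langle x,\zeta\rangle|\ge1/4$. Since $(1-1/e)/2>0.3$, this proves (5).

**Step 2: the rounding error.** Put $r_w=z_w-128\langle p_w,\zeta\rangle$. We claim that
$$\mathbb E\,r_w^2\le1/2. \tag{6}$$
At sources $r_w=0$. At a gate $g$,
$$r_{a'}=\frac{r_a+r_b}2+\varepsilon_g,\qquad r_{b'}=\frac{r_a+r_b}2-\varepsilon_g,$$
where $|\varepsilon_g|\le1/2$ and $\varepsilon_g$ has mean zero given all earlier choices.

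Fix an output wire $w$. Let $\pi_x$ be the probability that the backward walk from $w$ visits wire $x$. These numbers are deterministic. Let $\mathcal G$ be the set of gates up to and including the one that created $w$. Unrolling the recurrence gives
$$r_w=\sum_{g\in\mathcal G}\varepsilon_g(\pi_{a'}-\pi_{b'}).$$
For $g\in\mathcal G$ we have $\pi_a=\pi_b=(\pi_{a'}+\pi_{b'})/2$, so
$$\tfrac12(\pi_{a'}-\pi_{b'})^2=\pi_{a'}^2+\pi_{b'}^2-\pi_a^2-\pi_b^2 .$$
Among the wires created but not consumed by $\mathcal G$, only $w$ has a nonzero value of $\pi$. So the right side, summed over $\mathcal G$, telescopes to at most $\pi_w^2=1$. The $\varepsilon_g$ are uncorrelated, which gives $\mathbb E\,r_w^2\le\frac14\cdot2$. This proves (6).

**Step 3: correctness.** We have
$$z_a-z_b=128\langle p_a-p_b,\zeta\rangle+(r_a-r_b).$$
By (6), $\mathbb E(r_a-r_b)^2\le2$, so $\Pr[|r_a-r_b|\ge8]\le1/32$.

If $\Delta_g\le2^{-9}$, apply (4) with $y=1/16$. A trial flags $g$ with probability at most $3/32+1/32=1/8$.

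If $\Delta_g>1$, apply (5). A trial flags $g$ with probability at least $0.3-1/32>1/4$.

By Hoeffding's inequality, a gate of either kind is misclassified with probability at most $e^{-2\kappa/16^2}=e^{-\kappa/128}$.

**Step 4: the loads have short encodings.** Encode an integer $z$ by a sign bit followed by the Elias gamma code of $|z|+1$. This prefix-free code has length $O(\log(2+|z|))$, and the length is nondecreasing in $|z|$. Each wire stores its $\kappa$ loads, one per trial, as a single packed string.

By (4) and (6) there is an absolute constant $C_0$ with $\mathbb E\sqrt{2+|z_w|}\le C_0$ for every wire $w$. Let $Y_i$ be the average over all wires of $\log(2+|z_w|)$ in trial $i$. The AM–GM inequality gives $\mathbb E\,2^{Y_i/2}\le C_0$. The trials are independent, so Markov's inequality gives
$$\Pr\Big[\sum_iY_i\ge2\kappa\log(2C_0)\Big]\le2^{-\kappa}.$$
Outside this event, all strings together have $O(k\kappa)=O(k\lambda)$ bits.

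**Step 5: running time.** Every load has $O(\log n)$ bits. So a single load can be sampled, encoded or decoded in constant time, using standard tables to find the first set bit of a word. By (1), the source strings take $O(\sigma\kappa)=O(k)$ time.

To evaluate gates, put $\beta=\lfloor\lambda/4\rfloor$. We use a table indexed by the next $\beta$ bits of each input string, by $\beta$ fresh random bits, and by the number of remaining trials capped at $\beta$. The entry performs all remaining trials whose two codewords lie completely inside the two windows, using one random bit for each. It returns the output codewords, the numbers of trials and flags, and the numbers of bits consumed.

An output load is no larger in absolute value than the larger input load, so an entry has $O(\beta)$ bits. The table has $O(n^{3/4}\log n)$ entries and takes $O(n)$ time to build.

At a gate we alternate one table lookup with one trial performed directly. Each such round takes constant time. It either finishes the gate or consumes at least $\beta$ bits of one input. By Step 4, the total time is $O(k+k\lambda/\beta)=O(k)$. ∎

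The guard holds the edges of the accepted gates. If the test succeeds, Lemma 6 gives (G1), and every held gate has $\Delta_g\le1$.

### 3.3 Handling failures with tokens

Put $Q=8\kappa$. Every non-terminal wire $w$ has a counter $\tau_w$, initially 0.

Suppose a token is *offered* to a wire $w$. If $w$ is terminal or $\tau_w=Q$, the token disappears. Otherwise $\tau_w$ increases by one and the token enters the gate $g$ that consumes $w$. Then:

1. If this is the first token ever to enter $g$, it disappears, and the edge of $g$ is released if it is held.
2. Otherwise $g$ tosses a fresh coin with heads probability $1/(2Q)$. On heads the token disappears. On tails it is offered to an output of $g$. The tokens forwarded by $g$ go alternately to $a'$ and $b'$.

A gate keeps forwarding tokens whether or not its edge is held.

The operation $\mathrm{fail}(v)$ releases the loops at $v$ and offers $Q$ tokens to each non-terminal wire of $v$. There are at most $\kappa$ such wires. Each token is followed until it disappears.

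**Lemma 9.** A call to $\mathrm{fail}$ releases at most $\kappa Q+\kappa$ edges. Conditioned on any history, it takes $O(\kappa Q^2)$ time with probability at least $1-e^{-\kappa Q/4}$.

*Proof.* There are at most $\kappa$ loops and at most $\kappa Q$ tokens. Each token releases at most one edge.

The running time is $O(\kappa Q)$ plus a constant per coin toss. Each head removes a token. So if there are more than $4\kappa Q^2$ tosses, the first $4\kappa Q^2$ of them contain at most $\kappa Q$ heads. That many fresh tosses have $2\kappa Q$ heads in expectation, and the Chernoff bound gives the claim. ∎

**Lemma 10.** With probability at least $1-3ke^{-\kappa/3}$, the following holds after every operation: every non-terminal wire $w$ with $\tau_w=0$ has $d_w<1/4$.

*Proof.* At most $2Q$ tokens ever enter a gate. For the analysis, give each gate $g$ a list of $2Q$ independent coins in advance, and reveal them as they are needed. Let $\ell_g$ be the number of heads in the whole list, so $\mathbb E\,\ell_g=1$. Define
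$$\eta_w=\sum_gq_w(g)\,(1+\ell_g/2).$$
This quantity does not depend on which nodes fail. We show that between operations every non-terminal wire satisfies
$$Q\,d_w\le\tau_w+\eta_w. \tag{7}$$

We use induction on the order in which wires were created. If the node of $w$ has failed, then $\tau_w=Q$ and (7) holds. If the node has not failed and $w$ is a source, then $d_w=0$.

In the remaining case, $w$ is an output of a gate $g$ and its node has not failed. Then
$$d_w=\frac{d_a+d_b}2,\qquad\eta_w=\frac{\eta_a+\eta_b}2+1+\frac{\ell_g}2 .$$
The gate has forwarded at least $\tau_a+\tau_b-1-\ell_g$ tokens. By alternation, at least $(\tau_a+\tau_b-2-\ell_g)/2$ of them were offered to $w$. This lower bound is less than $Q$, so
$$\tau_w\ge\frac{\tau_a+\tau_b}2-1-\frac{\ell_g}2 .$$
Averaging (7) for $a$ and $b$ now gives (7) for $w$.

For a non-terminal wire $w$, the quantity $\sum_gq_w(g)\ell_g$ is a sum of independent variables in $[0,1]$, one for each coin. By (2), its mean is less than $\kappa$. By the Chernoff bound it is less than $2\kappa$, except with probability $e^{-\kappa/3}$. In that case (2) gives $\eta_w<2\kappa=Q/4$. A union bound over the wires, together with (7), proves the lemma. ∎

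**Proof of Proposition 3.** Requirement (G1) was shown in Section 3.2. Lemma 9 gives (G2) with $R=O(\kappa^2)$ and $W=O(\kappa^3)$.

No token has entered a gate that is still held, so its inputs have $\tau_a=\tau_b=0$. Lemma 10 then gives $d_a+d_b<1/2$, and Lemma 7 gives (G3). Held loops satisfy (G3) with the walk of length zero.

There are at most $k$ calls to $\mathrm{fail}$. So the total error probability in Lemmas 8–10 is at most $6n^2e^{-\kappa/128}$. This is at most $n^{-2c}$ when $C$ is large enough.

The good events behind Lemmas 8 and 10 do not depend on which nodes fail, and Lemma 9 holds conditioned on any history. Hence the bound also holds when failures are chosen adaptively. ∎

## 4. The deterministic guard

Meierhans and Probst Gutenberg [MP26] observed that explicit low-congestion paths suffice for deterministic dynamic connectivity. We obtain such paths, respecting the edge order, by holding the last edge of each of many short closed trails. A *trail* is a walk with no repeated edge.

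The next lemma is a form of short cycle decomposition [CGP+18]. Its pairing argument follows an idea of Parter and Yogev [PY19].

Let $h=\lceil\sqrt{2\lambda}\rceil$ and $D=2^h$, so that $D^h\ge n^2$.

**Lemma 11.** Suppose a multigraph has $\nu\le n^2$ nodes and $M\ge2\nu D^2$ edges. In $O(M)$ time one can find at least $M/(2D)$ edge-disjoint closed trails, each with $D$ edges.

*Proof.* Label the nodes with distinct $h$-digit numbers in base $D$. At stage $j$ we have $M_j$ edge-disjoint oriented trails. Each has $2^j$ edges, and its two ends agree in their first $j$ digits. Stage 0 consists of all edges, oriented arbitrarily.

To pass to stage $j+1$, put the trails into $\nu D$ buckets. The bucket of a trail is given by its start node and by digit $j+1$ of its end node. Pair up the trails in each bucket, discarding at most one. Join each pair at the common start node. The two ends of the joined trail agree in their first $j+1$ digits.

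We have $M_{j+1}\ge(M_j-\nu D)/2$. Hence $M_h\ge M/D-\nu D\ge M/(2D)$. The trails of stage $h$ are closed, because their ends have the same label.

Store each joined trail as its ends and two pointers, and expand the trails at the end. The time is $O(\sum_jM_j+h\nu D)=O(M)$. ∎

**Proof of Proposition 4.** With $\kappa=24D^2$, the graph $H$ has $\nu\le k/(8D^2)$ nodes, so $2\nu D^2\le k/4$.

While more than $k/4$ edges are not held, apply Lemma 11 to those edges. In each closed trail found, hold the edge that is last in the order, and store the trail as its *witness*. Each round holds more than $k/(8D)$ new edges. So there are at most $8D$ rounds, and they take $O(Dk)$ time in total.

Each node keeps a list of the witnesses through it. The witnesses of one round are edge-disjoint, so each list has at most $8D\kappa=O(D^3)$ entries. The operation $\mathrm{fail}(v)$ releases every held edge whose witness contains $v$. For an edge that is still held, the rest of its witness is the walk required by (G3). ∎

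## 5. From guards to dynamic MSF

This section proves Proposition 5.

### 5.1 The tree and its tour

Add a path of $n-1$ permanent dummy edges through all vertices, each heavier than every real edge. Dummy edges may be parallel to real ones. The graph is now always connected. The required MSF is its minimum spanning tree with the dummy edges removed.

*Step $t$* processes the $t$th update, and *time $t$* is the end of that step. Let $F_t$ be the minimum spanning tree at time $t$. We keep the tree in two standard structures, each with $O(\log n)$ worst-case time per operation.

* A dynamic tree [ST83] supports link, cut, and finding the heaviest edge on a path.
* An Euler tour [HK99, Tar97] is stored in a balanced search tree. The tour is a list with one item $(v,v)$ for each vertex and two *arcs* $(u,v),(v,u)$ for each tree edge, and it forms a closed walk. We can find the position of any item. Exchanging one tree edge for another cuts the list into $O(1)$ intervals, permutes them, deletes two arcs and inserts two arcs.

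An insertion is handled by one heaviest-edge query. Deleting a non-tree edge does not change the tree. The remaining case is the deletion of a tree edge $e$. We must then find the *replacement*, which is the lightest remaining edge between the two components of $F_{t-1}-e$. An edge joins these components if and only if exactly one of its ends lies between the arcs of $e$. This can be tested in $O(\log n)$ time.

**Records.** Whenever an edge becomes a non-tree edge, a new *record* for it is born. The record dies when the edge is deleted or enters the tree, and it then stores its time of death. In one step, at most one record is born, at most one record dies, and at most one edge leaves the tree. At most $n^2$ records are alive at once. For a set $A$ of records, $A|_s$ denotes its members that are alive at time $s$.

**Transcripts and trackers.** Each step stores a *transcript* of constant size. It lists the record that died, the positions of the deleted arcs, and the operations on the tour, described by positions.

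For $s\le t$, the tour at time $t$ consists of $O(t-s+1)$ *runs*. A run is either an interval of the tour at time $s$ or a single arc inserted later. A *tracker* started at time $s$ stores these runs, with their lengths, in a balanced search tree. It applies the next transcript in $O(\log n)$ time. In the same time it translates a position to the corresponding position at time $s$, or reports that the item is newer.

**Presentations.** Let $A$ be a set of records alive at time $s$. A *presentation of $A$ at time $s$* consists of two cross-linked arrays.

* The first lists $A$ by increasing weight.
* The second lists the $2|A|$ half-edges of $A$. Each is labelled with the position of its vertex in the tour at time $s$, and the array is sorted by these labels.

**Lemma 12.**

1. A set $A$ of live records can be presented at the current time in $O(|A|\log n)$ time.
2. From presentations of $A$ and $A'$ at the same time, we can present $A\cup A'$ in $O(|A|+|A'|)$ time.
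3. From a presentation of $A$ at time $s$ and the transcripts up to time $t\ge s$, we can present $A|_t$ at time $t$ in $O(|A|+(t-s+1)\log n)$ time.

*Proof.* For (1), query the positions and sort.

For (2), merge the arrays. The two copies of a shared record are adjacent in weight order. Drop one copy together with its half-edges.

For (3), drop the records that died by time $t$, and run a tracker from $s$ to $t$. Sort its old intervals by their positions at time $s$. One scan then splits the half-edge array into a block for each interval. Shift the labels within each block, and concatenate the blocks in their new order. ∎

All three operations leave their inputs unchanged.

### 5.2 Guarding a set of records

Let $N$ be a set of $k$ records presented at time $s$. If $k<\kappa$, we hold nothing and build no guard.

Otherwise, split the sorted half-edge array into consecutive groups of size $\kappa$, where the last group may be smaller. The groups are the nodes of a multigraph $H$. Its edges are the records of $N$, ordered by increasing weight. It has maximum degree at most $\kappa$ and $\lceil2k/\kappa\rceil\le3k/\kappa$ nodes. Build a guard on $H$.

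The *span* of a node is the interval of the time-$s$ tour between the smallest and largest labels in its group. Two spans can share only a vertex item. So every arc lies in at most one span.

The steps $s+1,s+2,\dots$ are *fed* to the guard in order, using a tracker started at time $s$. Feeding a step means applying the two rules below and then advancing the tracker.

* **(a)** If an edge leaves the tree and its arcs come from the time-$s$ tour, fail every node whose span contains one of these arcs.
* **(b)** If a record of $N$ dies, fail the nodes that contain its half-edges.

Nodes that have already failed are skipped. The nodes to fail are found with the tracker and binary search. Feeding a step causes at most four failures and takes $O(W+\log n)$ time.

**Lemma 13.** Suppose step $t>s$ deletes a tree edge $e$. Suppose the guard has been fed steps $s+1,\dots,t-1$, and rule (a) has been applied for $e$. If the guard has not erred, it does not hold the record of the replacement $f$.

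*Proof.* Suppose it does, and take the walk in $H$ given by (G3). No node of this walk has failed. By rule (b), the records on the walk are still alive. They are all lighter than $f$.

Consider two half-edges in the same node of the walk. Their vertices are joined by a segment of the time-$s$ tour that lies inside the span of this node. By rule (a), no edge of this segment has left the tree, and none of them is $e$. So the segment lies in $F_{t-1}-e$.

Inserting such segments gives a walk between the ends of $f$ in the current graph. It uses only edges of $F_{t-1}-e$ and edges lighter than $f$. The ends of $f$ lie in different components of $F_{t-1}-e$, so one of the lighter edges joins these components. This contradicts the choice of $f$. ∎

### 5.3 The hierarchy

Let $L=2\lambda$, so that $2^L\ge n^2$. Let $Z_t$ be the set of records that are alive at time $t$ and that, during step $t$, were born or were released by some guard. Put $Z_t=\emptyset$ for $t\le0$.

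There is a *job* $(i,s)$ for every level $0\le i\le L$ and every multiple $s$ of $2^i$. For $i<L$, its *parent* is the job $(i+1,s')$, where $s'$ is the largest multiple of $2^{i+1}$ smaller than $s$. Thus $s-s'\in\{2^i,2^{i+1}\}$.

Jobs with $s\le0$ do no work, and all their sets are empty. A job $(i,s)$ with $s>0$ presents two sets at time $s$:
$$B(i,s)=(Z_{s-2^i+1}\cup\dots\cup Z_s)|_s,$$
$$N(i,s)=\begin{cases}\big(N(L,s-2^L)\cup B(L,s)\big)|_s,&i=L,\\[2pt] \big(U(i+1,s')\cup Z_{s'+1}\cup\dots\cup Z_s\big)|_s,&i<L.\end{cases}$$
If $i\ge1$, the job then guards $N(i,s)$ as in Section 5.2. It also presents, at time $s$, the set $U(i,s)$ of those records of $N(i,s)$ that are not held initially.

**Schedule.**

* Job $(0,s)$ runs at the very end of step $s$.
* Job $(1,s)$ does its construction during step $s+1$ and is then fed that step.
* For $i\ge2$, job $(i,s)$ spreads its construction evenly over the $2^{i-2}$ steps after time $s$. In each of the next $2^{i-2}$ steps it is fed two transcripts.

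So for $i\ge1$, job $(i,s)$ has caught up by time $s+2^{i-1}$. From then on it is *ready* and is fed each step as that step happens. Every job $(i,s)$ is discarded after step $s+2^{i+1}$.

The parent of $(i,s)$ is ready by time $s'+2^i\le s$. It is kept through step $s'+2^{i+2}\ge s+2^{i+1}$. By induction, all proper ancestors of $(i,s)$ are ready by time $s$ and are kept at least as long as $(i,s)$.

**Step $t$** has four phases.

1. Determine $F_t$. If a tree edge $e$ is deleted, first apply rule (a) for $e$ in every ready job. The *candidates* are the live records that belong to $N(0,t-1)$ or have just been released. Choose the lightest candidate that joins the components of $F_{t-1}-e$.
2. Update the tree structures and report the change. Write the transcript and finish feeding it to the ready jobs.
3. Do the scheduled work of the jobs on levels $i\ge1$ that are not yet ready.
4. Present $Z_t$ and run job $(0,t)$.

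### 5.4 Correctness

**Lemma 14.** For every job $(i,s)$, each record alive at time $s$ belongs to $N(i,s)$ or is held at time $s$ by a proper ancestor of $(i,s)$.

*Proof.* No record is alive at a time $s\le0$. By induction on $s$, the set $N(L,s)$ contains all records alive at time $s$. We continue by downward induction on $i$.

Let $(i+1,s')$ be the parent, and let $x$ be alive at time $s$. If $x$ was born after time $s'$, it lies in $Z_{s'+1}\cup\dots\cup Z_s$ and hence in $N(i,s)$. Otherwise $x$ was alive at time $s'$, and the induction hypothesis leaves three cases:

* $x\in U(i+1,s')$;
* $x$ was held initially by the parent;
* $x$ was held at time $s'$ by a proper ancestor of the parent.

In the first case $x\in N(i,s)$. In the other two cases, the same guard either still holds $x$ at time $s$ or released it during one of the steps $s'+1,\dots,s$. A release puts $x$ in the corresponding set $Z_t$, and hence in $N(i,s)$. ∎

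Suppose step $t$ deletes a tree edge, and let $f$ be the replacement. Apply Lemma 14 to job $(0,t-1)$. The record of $f$ is in $N(0,t-1)$, or it is held at time $t-1$ by a ready job. In the second case, Lemma 13 shows that it is released in phase 1.

So $f$ is a candidate. Every candidate is an edge of the current graph, so the algorithm chooses $f$. By induction on $t$, the maintained tree is correct as long as no guard errs.

### 5.5 Running time

**Sizes.** In any step, at most two jobs per level are fed, and each is fed at most two transcripts. Each transcript causes at most four failures. So the number of releases and births in one step, and hence $|Z_t|$, is at most
$$\rho:=16RL+1=O(R\log n).$$
It follows that $|B(i,s)|\le2^i\rho$. We claim that
$$|N(i,s)|\le2^{i+2}\rho. \tag{8}$$

For $i=L$ this holds because $n^2\le2^L$. For $i<L$, downward induction and (G1) give
$$|U(i+1,s')|\le\max\{\kappa,\ |N(i+1,s')|/4\}\le2^{i+1}\rho .$$
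The sets $Z_{s'+1},\dots,Z_s$ add at most $2^{i+1}\rho$ records. This proves (8).

**Constructing a job.** Job $(i,s)$ uses the identity
$$B(i,s)=\Big(Z_s\cup\bigcup_{j=0}^{i-1}B(j,s-2^j)\Big)\Big|_s .$$
By the schedule, all sets on the right have been presented by time $s$. The job converts each of them to time $s$ by Lemma 12(3), and merges them in order of increasing $j$. Since $\rho\ge\log n$, the cost is a geometric sum bounded by $O(2^i\rho)$.

Next, $N(i,s)$ is obtained from at most three presented sets.

* For $i=L$, these are $N(L,s-2^L)$ and $B(L,s)$.
* For $i<L$, these are $U(i+1,s')$ and $B(i,s)$, together with $B(i,s-2^i)$ if $s-s'=2^{i+1}$.

Those that come from other jobs are available by time $s$. By Lemma 12 and (8), combining them costs $O(2^i\rho)$. Building $H$ and its guard, and extracting $U(i,s)$, costs $O(2^i\rho P)$.

**Cost of one step.** On each level, the schedule spends $O(\rho P)$ time per step on construction and $O(W+\log n)$ on feeding. By (8), phase 1 examines $O(\rho)$ candidates, at $O(\log n)$ time each. Presenting $Z_t$ costs $O(\rho\log n)$. The total is
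$$O\big(L(\rho P+W+\log n)+\rho\log n\big)=O(W\log n+PR\log^2n).$$

The first $t$ steps build at most $\sum_{i\ge1}t/2^i\le t$ guards. Initialization builds only the structures for the dummy path, in $O(n\log n)$ time.

No transcript, job or dead record is needed for more than $O(2^L)$ steps. So memory can be reused, and times can be stored modulo a sufficiently large constant multiple of $2^L$. Thus $O(\log n)$-bit words suffice for update sequences of any length. This proves Proposition 5. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** Combine Propositions 3 and 5. The update time is
$$O(\log^3n\cdot\log n+\log^2n\cdot\log^2n)=O(\log^4n).$$
To make this bound unconditional, the algorithm gives up if a guard exceeds its time budget or holds too few edges, or if no replacement is found. None of these happens unless a guard errs.

Each guard uses fresh random bits, drawn after its input is fixed. So, conditioned on the history before its construction, it errs with probability at most $n^{-2c}$, whatever the adversary does. At most $n^c$ guards are built. With probability at least $1-n^{-c}$ none of them errs, and then every output is correct. ∎

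**Proof of Theorem 2.** Combine Propositions 4 and 5. The update time is $O(D^4\log^2n)$, where $D=O(2^{\sqrt{2\log n}})$. Since $4\sqrt2<6$, this is $O(2^{6\sqrt{\log n}})$. ∎

Both algorithms also answer connectivity queries in $O(\log n)$ time. Two distinct vertices are connected exactly when the heaviest edge on their tree path is not a dummy edge.
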